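\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\E{\mathcal{E}}
\def\MA{\mathrm{MA}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\e{\varepsilon}
\def\l{\lambda}
\def\f{\varphi}
\def\p{\psi}
\def\o{\omega}
\def\z{\zeta}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}

\begin{document}

\title[The range of the Monge-Amp\`ere operator]
{The range of the Monge-Amp\`ere operator, from finite energy to bounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rearrangement invariant energy classes on a compact K\"ahler
manifold of dimension at least two for which the integrability criterion of
Guedj and Zeriahi describes the range of the Monge-Amp\`ere operator.
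For bounded potentials the range is not even convex, and we describe it by a
nonlinear criterion. We answer in the negative both the global bounded
subsolution problem and the local continuous subsolution problem of Ko\l odziej.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(X,\o)$ be a compact connected K\"ahler manifold of dimension $n$, with
$\int_X\o^n=1$. This article is about the equation
$$
[MA] \hskip2cm \MA(\f):=(\o+dd^c\f)^n=\mu,
$$
where $\mu$ is a probability measure and $dd^c=\frac{i}{\pi}\partial\bar\partial$.
We write $\o_\f=\o+dd^c\f$, and we let $\E$ be the class of $\o$-psh functions whose
non-pluripolar Monge-Amp\`ere measure has mass $1$. The equation has a solution in
$\E$ exactly when $\mu$ vanishes on pluripolar sets \cite{GZ07}. This solution is
unique up to a constant \cite{Di2}, and we call it the {\it potential} of $\mu$.
The problem is to tell from $\mu$ how singular its potential is.

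The model answer concerns the classes $\E^p=\{\f\in\E \,/\, \f\in L^p(\MA(\f))\}$.
It is the main theorem of \cite{GZ05}, and goes back to U.Cegrell \cite{Ce} for
domains of $\C^n$.

\begin{thm}[Guedj-Zeriahi, 2005]\label{GZ}
Fix $1\le p<\infty$. Then $\mu\in\MA(\E^p)$ if and only if $\E^p\subset L^p(\mu)$.
\end{thm}

This was extended to $p>0$ in \cite{GZ07}. After work of D.T.Do and D.-V.Vu
\cite{DV}, it was proved by T.Darvas, E.Di Nezza and C.H.Lu \cite{DDL} with $t^p$
replaced by any weight such that $\chi(\l t)\le\l^M\chi(t)$ for $\l\geq1$, and
in big classes. Faster weights and the case $p=\infty$ remained open.
E.Bedford asked whether the measures with bounded potential are characterized by an
integrability condition (\cite{Be}, \cite[Question 13]{DGZ}), and Orlicz classes
in domains of $\C^n$ were recently proposed as a way towards such a
characterization \cite{GZ26}.

We find the exact scope of Theorem \ref{GZ}. Let $Y$ be a rearrangement invariant
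space on $(0,1)$ (Definition \ref{ri}), and let $Y(\mu)$ be the corresponding space on
$(X,\mu)$. Set
$$
\E_Y:=\{\f\in\E\,/\,\f\in Y(\MA(\f))\},
$$
and let $b_Y(\l)$ be the norm in $Y$ of the compression $f\mapsto f(\l\,\cdot)$, $\l\ge1$.

\begin{thm}[MAIN THEOREM]\label{A}
Assume $n\ge2$. The following are equivalent:

1) $b_Y(\l)\to0$ as $\l\to+\infty$.

2) For every probability measure $\mu$, there is a unique $\f\in\E_Y$ with
$\MA(\f)=\mu$ and $\sup_X\f=-1$ if and only if $\E_Y\subset Y(\mu)$.

If 1) fails, there is a non-pluripolar probability measure $\mu\notin\MA(\E_Y)$
such that $\E_Y\subset Y(\mu)$, and which moreover satisfies every condition
\begin{equation}\label{lin}
\sup_{F\in\mathcal F}\int_X F\,d\mu<+\infty,\qquad
\mathcal F\text{ a family of Borel functions }F\geq 0,
\end{equation}
that is satisfied by all the measures in $\MA(\E_Y)$.
\end{thm}

Condition 1) says that $Y$ has a nontrivial Boyd index. It holds for the Lorentz
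spaces $L^{p,q}$, $0<p<\infty$, $0<q\le\infty$. For the Orlicz space of a convex
weight $\chi$ it holds if and only if $\chi(2t)=O(\chi(t))$ at infinity
(see \cite{BS}). It fails for $L^\infty$, so the answer to Bedford's question on
$X$ is negative.

One may still hope that the range is stable under domination, as it is whenever 2)
holds. S.Ko\l odziej conjectured this for $p=\infty$: a probability measure
$\mu\le A\,\MA(u)$, with $u$ bounded, should have a bounded potential
(\cite{Ko05}, \cite[Question 15]{DGZ}). The analogous statement is true in domains
of $\C^n$ \cite{Ko95}, and it is true on $X$ for H\"older continuous functions \cite{DD}.
We show that the conjecture fails on every $X$ of dimension at least two.
Let $\mathcal C$ be the space of continuous $\o$-psh functions with the uniform
distance. Generic is meant in the sense of Baire.

\begin{thm}\label{B}
Assume $n\ge2$. For a generic pair $(u_0,u_1)\in\mathcal C^2$, the potential of
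$$(1-t)\MA(u_0)+t\,\MA(u_1)$$
is unbounded for every $t\in(0,1)$. Consequently, for every $A>1$ there are
$u\in\mathcal C$ and a probability measure $\mu\le A\,\MA(u)$ whose potential is unbounded.
\end{thm}

The condition $A>1$ is optimal, since $A=1$ forces $\mu=\MA(u)$. The same construction
settles the local continuous subsolution problem \cite[Question 14]{DGZ}. This problem has a
positive answer when the subsolution is H\"older continuous \cite{Ng}, and more generally under
a Dini type condition \cite{KN}.

\begin{thm}\label{C}
Let $\Omega\subset\C^n$, $n\ge2$, be a bounded hyperconvex domain, and let $\mathcal C_0$ be the
set of functions which are continuous on $\overline\Omega$, psh in $\Omega$ and zero on
$\partial\Omega$. There are $u\in\mathcal C_0$ and a compactly supported positive measure
$\mu\le(dd^cu)^n$ such that $(dd^c\f)^n=\mu$ has no solution $\f\in\mathcal C_0$.
\end{thm}

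By Theorem \ref{B}, a description of the measures with bounded potential can be neither
convex in $\mu$ nor invariant under domination. We give one in Theorem \ref{D}.
We do not decide whether $\MA(\E_Y)$ is convex for the other spaces $Y$ that violate 1).

Our results contradict Theorem 1.1 and Corollary 1.2 of the preprint \cite{Vu}, which
announce a linear criterion for boundedness and Ko\l odziej's conjecture. The faulty step
is Corollary 2.3 there. An inequality $E\le Cp^C(E^{p/(p+1)}+b)$ gives
$E\le(2Cp^C)^{p+1}+2Cp^Cb$, and the first term cannot be dropped.

\vskip.2cm

The article is organized as follows. {\it Section 1} contains the estimates on the classes
$\E_Y$, and the main theorem is proved in {\it section 2}. In {\it section 3} we build long
holomorphic discs by the method of E.Poletsky \cite{Po}, with the $\bar\partial$-correction
used by J.-P.Rosay \cite{Ro}. In {\it section 4} we perturb two K\"ahler forms in a thin tube
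around such a disc. Each perturbation forces the potential to drop by nearly the Nevanlinna
characteristic of the disc. The two drops add up, with weights $(1-t)^{1/n}$ and $t^{1/n}$,
and $\o$ can only compensate for a total weight $1$. This gives Theorems \ref{B} and \ref{C}
in {\it section 5}. The nonlinear criterion is proved in {\it section 6}.

\section{The classes $\E_Y$}

We use freely the basic pluripotential theory of \cite{GZ17}, in particular the
comparison principle: $\int_{(u<v)}\MA(v)\le\int_{(u<v)}\MA(u)$ for $u,v\in\E$.

\begin{defi}\label{ri}
Let $\|\cdot\|\in[0,\infty]$ be a positively homogeneous functional on the measurable
functions $f:(0,1)\to[0,\infty]$, which only depends on the distribution of $f$. Assume that
$0<\|1\|<\infty$, that $\|f+g\|\le\kappa(\|f\|+\|g\|)$ for some $\kappa\geq 1$, and that
$f_j\nearrow f$ implies $\|f_j\|\nearrow\|f\|$. Then $Y=\{f\,/\,\|f\|<\infty\}$ is called a
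rearrangement invariant space.
\end{defi}

Extend functions by zero to $[1,\infty)$ and set
$$b_Y(\l)=\sup\{\|f(\l\,\cdot)\|\ /\ f\text{ nonincreasing},\ \|f\|\le1\}.$$
This function is nonincreasing, submultiplicative and at most $1$ on $[1,\infty)$.
So either it tends to $0$, or it is identically $1$.

If $m:(0,\infty)\to[0,\infty]$ is nonincreasing, let $[m]$ be the norm of
$x\mapsto\inf\{t>0\,/\,m(t)\le x\}$. The axioms give $\|f(\cdot/2)\|\le2\kappa\|f\|$, and then
\begin{equation}\label{br}
[m(\cdot/c)]=c[m],\qquad \Big[\sum_{j\ge1} m_j\Big]\le\sum_{j\ge1} C^j[m_j],\qquad
[m/\l]\le b_Y(\l)[m],
\end{equation}
the last one for $m\le1\le\l$. If $[m]<\infty$ then $m(t)\to0$ at infinity.
The space $Y(\mu)$ is defined by the finiteness of $\|u\|_\mu:=[t\mapsto\mu(|u|>t)]$.
For $u\in\E$, $u\le0$, we set
$$m_u(t):=\MA(u)(u<-t)\quad\text{and}\quad e(u):=[m_u].$$

The first part of the next lemma is standard. The second will replace the summation
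argument of \cite[Lemma 3.6]{GZ05}.

\begin{lem}\label{basic}
1) If $u,\f\in\E$ are $\leq 0$, then $\MA(\f)(u<-2t)\le m_\f(t)+m_u(t)$.

2) There is $\e>0$ such that if $u_j\in\E$, $u_j\le0$ and $\sup_je(u_j)<\infty$, then
$u=\sum_{j\ge1}\e^ju_j$ belongs to $\E_Y$.
\end{lem}

\begin{proof}
We have $(u<-2t)\subset(\f<-t)\cup(u<\f-t)$ and $(u<\f-t)\subset(u<-t)$, so 1) follows from the
comparison principle.

Take $\e\le1/8$. Since $|\sup u_j|\,\|1\|\le e(u_j)$, the function $u$ is $\o$-psh.
Fix $t>0$, and set $v=\max(u,-2t)$ and $t_j=(2\e)^{-j}t/2$. Then $m_v(t_j)=0$ and
$(u\le-2t)\subset\bigcup_j(u_j<-2t_j)$. By 1),
$$
1-\MA(u)(u>-2t)=\MA(v)(u\le-2t)\le m(t):=\sum_jm_{u_j}(t_j).
$$
By \eqref{br}, $[m]<\infty$ if $\e$ is small. Hence $u\in\E$ and $e(u)\le2[m]$.
\end{proof}

\begin{lem}\label{gain}
There is $C_0\ge1$ such that for all bounded $\o$-psh functions $\f$ with $\sup_X\f=0$ and
all $\l\ge C_0$,
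$$e(\f/\l)\le C_0+C_0\,b_Y(\l/C_0)\,e(\f)/\l.$$
\end{lem}

\begin{proof}
Fix $t\ge2$ and set $s=\l t/2$, $E=(\f<-2s)$. The comparison principle, applied to one factor at a
time, gives $\int_E\o_\f^j\wedge\o^{n-j}\le m_\f(s)$. Since $\o_{\f/\l}\le\o+\o_\f/\l$, we get
$$m_{\f/\l}(t)\le\int_E\o^n+\frac{2^n}{\l}m_\f(s).$$
Recall that $\int_E\o^n\le C\,Cap_\o(E)^2$ and $Cap_\o(E)\le C/s\le C/\l$, where $Cap_\o$ is the
Monge-Amp\`ere capacity. Lemma \ref{basic}.1 also gives $Cap_\o(E)\le m_\f(s)$. Therefore
$m_{\f/\l}(t)\le C\l^{-1}m_\f(\l t/2)$ for $t\ge2$, and we conclude by \eqref{br}.
\end{proof}

\section{Proof of the main theorem}

\subsection{The criterion}
If $\mu\in\MA(\E_Y)$, then $\E_Y\subset Y(\mu)$ by Lemma \ref{basic}.1, whatever $Y$ is.
Assume now that $b_Y(\l)\to0$ and $\E_Y\subset Y(\mu)$. We have
$$C_\mu:=\sup\{\|u\|_\mu\ /\ u\le0,\ e(u)\le2C_0\}<\infty.$$
Otherwise we could choose such functions $u_j$ with $\|u_j\|_\mu>j\e^{-j}$, and
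$\sum\e^ju_j$ would belong to $\E_Y\setminus Y(\mu)$.

Fix $A>0$. Let $w$ be bounded and $\o$-psh, with $\sup w=0$ and $e(w)\le R$. If $R$ is large in
terms of $A$, Lemma \ref{gain} with $\l=R/A$ gives $e(w/\l)\le2C_0$, hence
$\|w\|_\mu\le C_\mu R/A$. As $A$ is arbitrary,
\begin{equation}\label{little}
\sup\{\|w\|_\mu\ /\ w\text{ bounded},\ \sup w=0,\ e(w)\le R\}=o(R).
\end{equation}
Let $\p$ be $\o$-psh with $\sup\p=0$. Applying \eqref{little} to $\max(\p,-j)$, with $R=j\|1\|$,
we find $\mu(\p=-\infty)=0$. So $\mu$ is non-pluripolar. Let $\f$ be its potential, with $\sup\f=0$,
and set $\f_j=\max(\f,-j)$. Then $m_{\f_j}(t)=\mu(\f<-t)$ for $t<j$, so that
$e(\f_j)=\|\f_j\|_\mu$. By \eqref{little} this sequence is bounded. Thus $\|\f\|_\mu<\infty$,
that is $\f\in\E_Y$. This proves $1)\Rightarrow2)$, in any dimension.

\subsection{A mean value inequality}
We need the following inequality of S.Dinew \cite{Di1}. If $u,v$ are bounded psh functions, $\nu$ is
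non-pluripolar, $(dd^cu)^n\ge F\nu$ and $(dd^cv)^n\ge G\nu$, then
\begin{equation}\label{mixed}
dd^cu\wedge(dd^cv)^{n-1}\ge F^{1/n}G^{1-1/n}\nu.
\end{equation}
For $a,S>0$, let $P$ be one of the two functions
\begin{gather*}
\max(-1,S^{-1}\log|z|)\quad\text{on }\C^n,\\
\max(-1,a^{-1}\log|\z|,S^{-1}\log|z|)\quad\text{on }\C_\z\times\C_z^{n-1}.
\end{gather*}
For $0<\e\le1$ we have $(dd^c\max(P,-\e))^n=c_P\,\sigma_\e$ (see \cite{Bl}). In the first case
$c_P=S^{-n}$, and $\sigma_\e$ is the invariant probability measure on the sphere $|z|=e^{-\e S}$.
In the second case $c_P=a^{-1}S^{1-n}$, and $\sigma_\e$ is the invariant probability measure on
$\{|\z|=e^{-\e a}\}\times\{|z|=e^{-\e S}\}$.

\begin{lem}\label{mean}
Let $\Psi$ be psh near $(P\le-\e)$. Assume that its non-pluripolar Monge-Amp\`ere measure is
at least $g^n(dd^cP)^n$, where $g\ge0$ is continuous. Then
$$\int\Psi\,d\sigma_\e-\int\Psi\,d\sigma_1\ge(1-\e)\int g\,d\sigma_1.$$
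\end{lem}

\begin{proof}
Assume first that $\Psi$ is bounded and that $g$ is only bounded and Borel. Set $Q=\max(P,-\e)$.
The function $Q-P\ge0$ has compact support and equals $1-\e$ on the support of $\sigma_1$.
We integrate by parts, discard nonnegative terms and use \eqref{mixed}:
\begin{align*}
\int\Psi\,\big((dd^cQ)^n-(dd^cP)^n\big)&\ge\int(Q-P)\,dd^c\Psi\wedge(dd^cP)^{n-1}\\
&\ge(1-\e)\int g\,(dd^cP)^n.
\end{align*}
In general, apply this to $\max(\Psi,-j)$ and $g\mathbf 1_{(\Psi>-j)}$, and let $j\to\infty$.
\end{proof}

\subsection{Sharpness}
Assume $n\ge2$ and $b_Y\equiv1$. We construct the measure $\mu$ of Theorem \ref{A}, which
also proves $2)\Rightarrow1)$.

Fix a small coordinate ball $B=\{|z|<r_0\}$, a smooth $\o$-psh function $\rho\le0$ with
$\o_\rho=0$ on $B$, and a function $G\le0$, equal to $\log|z|$ on $B$ and smooth elsewhere, such that
$\o_\rho+c\,dd^cG\ge0$ for some $c\in(0,1]$. To get them, flatten a local potential of $\o$
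near a strict minimum by a regularized maximum, and cut off $\log|z|$ where $\o_\rho=\o$.

For $K\geq1$ choose integers $J_K\ge4$ with $\exp(-2^{J_K})<r_0$, so large that
\begin{equation}\label{JK}
J_K^{1-1/n}\,2^{-K/n}(2\kappa)^{-K}\longrightarrow+\infty.
\end{equation}
Set $\eta_K=2^{-K}/J_K$ and $\l_K=4^{nJ_K}/(\eta_Kc^n)$. Choose nonincreasing functions $f_K$
with $\|f_K\|\le1$ and $\|f_K(\l_K\cdot)\|\ge1/2$. Then $f=1+\sum(2\kappa)^{-K}f_K$ belongs to $Y$.

Fix $K$, and write $J=J_K$ and $L_l=f(2^{-nJl})$ for $l\ge1$. Define a set $I$ of integers as
follows: $1\in I$, and the successor of $l\in I$ is the first $l'$ with $L_{l'}\ge2L_l$, if there
is one. For $0\le j\le J$ put $\tau_{l,j}=2^{-Jl-j}$, and let $\Sigma_{l,j}\subset B$ be the
sphere $\log|z|=-L_l/\tau_{l,j}$. For $1\le j\le J$ consider
$$u_{K,j}=\rho+c\sum_{l\in I}\max(\tau_{l,j}G,-L_l).$$
This function is $\o$-psh, and uniformly bounded off $B$. On $B$ the sum is a convex function of
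$\log|z|$ whose slope tends to $0$ at $-\infty$, so $u_{K,j}\in\E$.
The measure $\MA(u_{K,j})$ is radial on $B$, where it is carried by the spheres $\Sigma_{l,j}$, $l\in I$.
It gives mass at least $(c\tau_{l,j})^n$ to $\Sigma_{l,j}$, and mass at most
$(2\tau_{l,j})^n\le2^{-nJl}$ to the closed ball bounded by $\Sigma_{l,j}$.
On this sphere $|u_{K,j}|\le C+3L_l$. It follows that $m_{u_{K,j}}\le m$, where $m$ is the
distribution function of $C+3f$ and $C$ is independent of $K,j$. We set
$$\mu=\sum_{K\ge1}\eta_K\sum_{j=1}^{J_K}\MA(u_{K,j}).$$

By Lemma \ref{basic}.1, $\mu(u<-2t)\le m(t)+m_u(t)$ for all $u\le0$ in $\E$. Hence
$\E_Y\subset Y(\mu)$. Let $\mathcal F$ be such that \eqref{lin} holds on $\MA(\E_Y)$. Then
$\int F\,\MA(u)$ is bounded for $F\in\mathcal F$, $u\leq 0$ and $e(u)\le[m]$. Otherwise
Lemma \ref{basic}.2 would give a contradiction, since $\MA(\sum_i\e^iu_i)\ge\e^{jn}\MA(u_j)$.
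Thus $\mu$ satisfies \eqref{lin}.

It remains to show that the potential $\f$ of $\mu$ is not in $\E_Y$. Normalize it so that
$\Psi=\f-\rho\le0$. On $B$ we have $dd^c\Psi=\o_\f$. Fix $K$ and $l\in I$. We apply
Lemma \ref{mean} with $S=L_l/\tau_{l,j}$, $\e=1/2$ and $g=c\,\eta_K^{1/n}L_l$. The mean value of
$\Psi$ drops by at least $g/2$ from $\Sigma_{l,j-1}$ to $\Sigma_{l,j}$. Its mean value on
$\Sigma_{l,J-1}$ is therefore at most $-(J-1)g/2$. The lower bound for the Poisson kernel yields
$$|\f|\ge|\Psi|\ge c'J\eta_K^{1/n}L_l\quad\text{on }\Sigma_{l,J},$$
with $c'>0$ independent of $K,l$. Moreover $\mu(\Sigma_{l,J})\ge\l_K^{-1}2^{-nJ(l-1)}$.

Given $x<1/\l_K$, take $l'\geq 1$ with $2^{-nJl'}\le\l_Kx<2^{-nJ(l'-1)}$, and let $l$ be the
largest element of $I$ with $l\le l'$. Then $x<\mu(\Sigma_{l,J})$ and $f(\l_Kx)\le L_{l'}\le2L_l$.
So the decreasing rearrangement of $|\f|$ with respect to $\mu$ is at least
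$\frac{c'}2J\eta_K^{1/n}f(\l_K\cdot)$. We obtain
$$\|\f\|_\mu\ge\tfrac{c'}4\,J_K\,\eta_K^{1/n}(2\kappa)^{-K}$$
for all $K$, and $\|\f\|_\mu=\infty$ by \eqref{JK}. \hfill$\Box$

\section{Holomorphic discs}

In this section and the next, $Z$ is a complex manifold of dimension $n\ge2$ with two
K\"ahler forms $\a_0,\a_1$, and $\Omega$ is a relatively compact open subset of $Z$.
We allow $\Omega=Z$ when $Z$ is compact. A {\it disc} is a holomorphic immersion $f$ of a
neighborhood of the closed unit disc $\overline\D$ into $\Omega$. We normalize lengths by
$f^*\a_i=|f'|_{\a_i}^2dd^c|\z|^2$, and use $\a_0$ when no form is specified. Set
$d(p)=\min(1,\mathrm{dist}(p,Z\setminus\Omega))$. For a smooth closed real $(1,1)$-form $\theta$, put
$$T_\theta(f)=\int_\D\log\frac1{|\z|}\,f^*\theta.$$
We write $\langle h\rangle$ for the mean value of $h$ on $\partial\D$. By Jensen's formula,
$T_\theta(f)=\langle\rho\rangle-\rho(0)$ if $f^*\theta=dd^c\rho$. Functions on $\partial\D$ are
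regarded as functions of $\arg\z$ on $\C^*$. The constants $C$ only depend on $(\Omega,\a_0,\a_1)$.

There is a smooth family of holomorphic charts $E_p:\{w\in T_pZ\,/\,|w|<r_1\}\to Z$, for $p$ near
$\overline\Omega$, with $E_p(0)=p$ and $dE_p(0)=\mathrm{id}$. Indeed, given finitely many
charts $z_j$ and a partition of unity $\chi_j$, it suffices to invert the maps
$q\mapsto\sum\chi_j(p)\,dz_j(p)^{-1}(z_j(q)-z_j(p))$.

Given a disc $f$, trivialize $f^*TZ$ holomorphically near $\overline\D$ and set
$\Phi(\z,w)=E_{f(\z)}(w)$. The map $\z\mapsto\Phi(\z,w(\z))$ is holomorphic if and only if
\begin{equation}\label{dbar}
\partial w/\partial\bar\z=H(\z,w),\qquad H:=-(\partial_w\Phi)^{-1}\partial_{\bar\z}\Phi.
\end{equation}
The function $H$ is smooth, and holomorphic in $w$. It is $O(|w|^2)$, because $\Phi(\z,0)$ and
$\partial_w\Phi(\z,0)$ are holomorphic.

\begin{lem}\label{step}
Let $r>0$ be small enough, depending only on $(\Omega,\a_0,\a_1)$, and let $f$ be a disc. There are
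smooth functions $h_0,h_1$ on $\partial\D$, with $C^{-1}r^2d(f)^2\le h_i\le Cr^2$, and discs $f_N$
converging to $f$ locally uniformly in $\D$, such that for every $R>0$ and all large $N$:

1) $|f_N'|\ge\frac12|f'|$ on $\overline\D$;

2) $f_N^*\a_i\ge(1-Cr)\,h_i\,dd^c|\z^N|^2$ on $\{e^{-R/N}\le|\z|\le1\}$;

3) $|T_{\a_i}(f_N)-T_{\a_i}(f)-\langle h_i\rangle|\le Cr\langle h_i\rangle$.
\end{lem}

\begin{proof}
Since $n\ge2$, the orthogonal complement of $f'$ has a nonvanishing section over $\partial\D$.
Approximating such a section by Laurent polynomials, we find a $\C^n$-valued polynomial $\xi$
and an integer $m$ such that, on $\partial\D$,
$$r\,d(f)\le|\xi|\le2r\,d(f),\qquad|(\xi,f')|\le\tfrac1{10}|\xi||f'|.$$
Here the factor $\z^{-m}$ of the Laurent polynomial has been removed, which does not affect these
inequalities. Set $h_i=|\xi|^2_{\a_i}$ on $\partial\D$.

We solve \eqref{dbar} on $D_N=\{|\z|<1+1/N\}$ in the form $w=\z^N(\xi+g)$. The equation becomes
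$$\partial g/\partial\bar\z=G_N(\z,g):=\z^{-N}H(\z,\z^N(\xi+g)).$$
For $g$ small, $G_N$ is smooth, $G_N$ and $\partial_gG_N$ are $O(|\z|^N)$, and the first derivatives
of $G_N$ in $\z$ are $O(N)$. The Cauchy transform maps $L^3(D_N)$ to $C^0$ with bounded norm, and
$\z^N\to0$ in $L^3(D_N)$. The contraction principle thus gives a solution $g$ which tends to $0$
uniformly. For $\z_0\in\overline\D$, the function $\tilde g(\l)=g(\z_0+\l/N)$, $|\l|<1$, solves an
equation $\partial\tilde g/\partial\bar\l=\tilde G(\l,\tilde g)$ with $\|\tilde G\|_{C^1}=O(1/N)$.
By interior elliptic estimates, $\tilde g\to0$ in $C^{1/2}$ and then in $C^1$ on smaller discs.
Hence $\nabla g=o(N)$ uniformly on $\overline\D$.

Set $f_N=\Phi(\z,w(\z))$. For large $N$ we have $|w|\le7r\,d(f)$, so $f_N$ takes its values in
$\Omega$. Differentiating, we get, uniformly on $\overline\D$,
$$f_N'=dE_{f(\z)}(w)\big(f'+N\z^{N-1}(\xi+o(1))\big).$$
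The map $dE_{f(\z)}(w)$ multiplies $\a_i$-lengths by a factor between $1-C|w|$ and $1+C|w|$.
The second term in the parenthesis is almost orthogonal to the first near $\partial\D$, and
tends to $0$ elsewhere. This gives 1), and 2) is clear.

For 3), expand $|f_N'|^2_{\a_i}$. The term $|f'|^2_{\a_i}$ contributes $T_{\a_i}(f)+o(1)$, since $w\to0$
in $\D$. The cross term contributes $o(1)$. The last term contributes
$(1+O(r))\langle h_i\rangle$, because the probability measures $\log\frac1{|\z|}\,dd^c|\z^N|^2$ on $\D$
converge to the normalized arc length.
\end{proof}

Let $U=\D_\z\times\mathbb B_z$, where $\mathbb B$ is the unit ball of $\C^{n-1}$. A {\it tube}
around $f$ is a local biholomorphism $F$ from a neighborhood of $\overline U$ to $\Omega$, with
$F(\z,0)=f(\z)$, such that

-- each point has at most two preimages in $\overline U$;

-- if $\z_1\ne\z_2$ in $\overline\D$ and $f(\z_1)=f(\z_2)$, then $f'(\z_1)$ and $f'(\z_2)$ are not parallel.

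\begin{lem}\label{tube}
Every disc is a uniform limit, near $\overline\D$, of discs which admit a tube.
\end{lem}

\begin{proof}
For small $t\in\C^n$, the contraction principle gives a solution $w_t=t+O(|t|^2)$ of \eqref{dbar}
on a fixed neighborhood of $\overline\D$, holomorphic in $t$. The map
$\mathcal S(\z,t)=\Phi(\z,w_t(\z))$ is holomorphic, and $\partial_t\mathcal S$ is invertible.
Consider the discs $\mathcal S(\z,t(\z))$, where $t(\z)$ is a polynomial of degree at most $3$ with
small coefficients. Their values at three distinct points, and their $1$-jets at two distinct
points, depend submersively on the coefficients. A triple point is a condition of codimension $2n>3$,
and a self-tangency one of codimension $2n-1>2$. So neither occurs for almost all coefficients.

Now let $f$ have no triple point and no self-tangency. Build $\mathcal S$ from a trivialization whose
first vector is $f'$, and set $F(\z,z)=\mathcal S(\z,(0,\tau z))$. By compactness and local
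injectivity, this is a tube when $\tau$ is small.
\end{proof}

The next lemma extends to $Z$ a perturbation whose positivity is only known along the disc.

\begin{lem}\label{ext}
Let $F$ be a tube around $f$, let $\a$ be a K\"ahler form on $Z$, and let $\g\ge0$ be a continuous
$(1,1)$-form with compact support in $\D$ such that $\g<f^*\a$. Let $w_S$, $S\ge1$, be continuous
functions supported in a fixed compact subset of $U$. Assume that $dd^cw_S\ge-\g$ on $(|z|<1/2)$,
and that for each $\tau>0$, $dd^cw_S\ge-o(1)F^*\a$ on $(|z|>\tau)$ as $S\to\infty$.

Given $\e>0$, there is $\tau>0$ such that for all large $S$ one can find a continuous $\a$-psh
function $v$, with compact support in $\Omega$ and $|v|\le2\sup|w_S|+\e$, satisfying
$$F^*(\a+dd^cv)\ge dd^cw_S+\g\quad\text{on }(|z|<\tau).$$
\end{lem}

\begin{proof}
Let $\b=dd^c|z|^2$ and $Q_\tau=\mathrm{supp}\,\g\times\{|z|\le3\tau\}$. There are $M>0$ and
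$c\in(0,1)$ such that, for all small $\tau$ and at every point $p\in\Omega$,
\begin{equation}\label{pos}
\a+\sum_{q\in Q_\tau\cap F^{-1}(p)}F_*(M\b-\g)(q)\ge c\,\a.
\end{equation}
By compactness it is enough to check this for $\tau=0$. If there is one preimage, $F^*\a-\g$ is
positive on the kernel of $\b$. If there are two, the sum of the two forms $F_*\b$ is positive
definite, since their kernels are distinct lines. In both cases a large $M$ works.

Let $0\le\eta\le1$ be smooth with compact support in $U$, and equal to $1$ near $Q_0$ and near
the supports of all the $w_S$. Consider
$$\sigma=\d\,\eta\log(|z|^2+\d^{3/2}).$$
As $\d\to0$, $\sigma\to0$ uniformly and the terms of $dd^c\sigma$ involving derivatives of $\eta$
are $O(\d^{1/4})$. Moreover $dd^c\sigma=\d^{-1/2}\b$ on $Q_0$. We fix $\d$ and then $\tau<1/6$ so that
$|\sigma|\le\e/2$ and
$$dd^c\sigma\ge-\tfrac c4F^*\a\ \text{ on }U,\qquad dd^c\sigma\ge M\b-\tfrac c4F^*\a\ \text{ on }Q_\tau.$$
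Let $0\le\chi(z)\le1$ be continuous, equal to $1$ for $|z|\le2\tau$ and to $0$ for $|z|\ge3\tau$.
By \eqref{pos}, $\Theta:=\a+F_*(dd^c\sigma-\chi\g)\ge\frac c2\a$. For large $S$ the current
$\Gamma=dd^cw_S+\chi\g+\frac c4\eta F^*\a$ is positive, and it has compact support in $U$.
The function $v=F_*(w_S+\sigma)$ satisfies
$$\a+dd^cv=\Theta-\tfrac c4(F_*\eta)\a+F_*\Gamma\ge F_*\Gamma,$$
because $F_*\eta\le2$. The lemma follows, since $F^*F_*\Gamma\ge\Gamma$.
\end{proof}

\section{Perturbing two K\"ahler forms}

\begin{pro}\label{key}
Let $\theta$ be a smooth closed real $(1,1)$-form on $Z$, $x\in\Omega$ and $\e>0$. There are a
disc $f$ with $\mathrm{dist}(f(0),x)<\e$, and continuous $\a_i$-psh functions $v_i$ with compact
support in $\Omega$ and $|v_i|\le\e$, such that:

1) either $T_{\a_0}(f)>1/\e$ or $\langle d(f)^2\rangle<\e$;

2) if $c_0,c_1\in[0,1]$ and $\f\le0$ is a bounded $\theta$-psh function on $\Omega$ with
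$(\theta+dd^c\f)^n\ge c_i^n(\a_i+dd^cv_i)^n$ for $i=0,1$, then
$$\f(f(0))\le T_\theta(f)-(1-\e)\big(c_0T_{\a_0}(f)+c_1T_{\a_1}(f)\big)+\e.$$
\end{pro}

\begin{proof}
We may assume that $\e$ is small, and it suffices to prove 2) with an absolute multiple of
$\e$ in place of $\e$. Write $s=\log|\z|$.

Since $\int_{-\infty}^04|y|e^{2y}dy=1$, there are $R>2$, $\d\in(0,1)$ and a smooth convex
function $q$ on $\R$ such that
$$q=0\text{ on }(-\infty,-R],\quad q''\le4(1+\e)e^{2y},\quad
\mathrm{supp}\,q''\subset[-R,-\d],\quad q(-\d)>1.$$
Let $\vartheta$ be smooth and nonincreasing on $\R$, equal to $1$ on $(-\infty,-2]$ and to $0$ on
$[-1,\infty)$. Let $\p(z)\le0$ be equal to $\log|z|$ for $|z|\le1/2$, smooth off the origin, and
compactly supported in $\mathbb B$.

\vskip.1cm
{\it Step 1: the disc.} Fix $r$ small with respect to $\e$, so that $Cr\le\e$ in Lemma \ref{step}.
Start from a disc $f_0$ centered at $x$ with $T_{\a_i}(f_0)<\e$. Applying Lemma \ref{step} to
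$f_{k-1}$, we get functions $h_{k,0},h_{k,1}$ and then, after choosing $N=N_k$, a disc $f_k$.
We require $N_{k+1}>RN_k/(\d\e^2)$, and we set
\begin{gather*}
a_{k,i}=\e^i\d/N_k,\qquad B_{k,i}(\z)=s\,\vartheta(N_{k+1}s)/a_{k,i},\\
A_k=\Big\{-\frac R{N_k}\le s\le-\frac1{N_{k+1}}\Big\},\qquad
A_k'=\Big\{-\frac{2R}{N_k}\le s\le-\frac1{2N_{k+1}}\Big\}.
\end{gather*}
Let $C_k$ be a constant such that, for $i=0,1$ and $h=h_{k,i}$,
$$(\e h)^{-1}dh\wedge d^ch+|dd^ch|\le C_k\,dd^c|\z|^2\quad\text{when }|\z|\ge1/2.$$
It is known before $N_k$ is chosen. If the $N_k$ increase fast enough, then $A_k'\subset(|\z|\geq 1/2)$,
$\mathrm{dist}(f_k(0),x)<\e$, and each disc $f=f_K$ satisfies, for $1\le k<K$,
\begin{align}
h_{k,i}\,dd^cq(N_ks)&<(1+4\e)f^*\a_i&&\text{on }(-R\le N_ks\le-\d),\label{c1}\\
h_{k,i}\,|dd^cB_{k,i}|&<2^{-k}\e f^*\a_i&&\text{on }(-2\le N_{k+1}s\le-1),\label{c2}\\
C_k\,dd^c|\z|^2&<2^{-k}\e f^*\a_i&&\text{on }A_k'.\label{c3}
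\end{align}
Indeed \eqref{c1} holds for $f_k$ by Lemma \ref{step}.2. Next, \eqref{c2} holds for $f_{k+1}$,
since its left side is $O(N_{k+1})$ and its right side is of order $N_{k+1}^2$.
By Lemma \ref{step}.2 we can make $|f_k'|$ as large as we wish on $(-2R\le N_ks\le0)$, so
\eqref{c3} holds for $f_{k+1}$ by Lemma \ref{step}.1. These are strict inequalities on compact
subsets of $\D$, so they persist when the subsequent $N_l$ are large.

By Lemma \ref{step}.3, $T_{\a_0}(f_{k+1})\ge T_{\a_0}(f_k)+C^{-1}r^2\langle d(f_k)^2\rangle$.
Hence some $f=f_K$, $K\ge2$, satisfies 1). The same lemma gives
\begin{equation}\label{T}
T_{\a_i}(f)<3\e+(1+\e)\sum_{k<K}\langle h_{k,i}\rangle.
\end{equation}
By Lemma \ref{tube} we may perturb $f$, keeping all these strict inequalities, so that it has a tube $F$.

\vskip.1cm
{\it Step 2: the perturbations.} For large $S$ and $1\le k<K$, set $S_{k,i}=\e^{2k+i}S$ and
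\begin{gather*}
W_{k,i}=\max\big(-1,\ -q(N_ks),\ B_{k,i},\ \p(z)/S_{k,i}\big),\\
w_{k,i}=h_{k,i}\big(W_{k,i}+\tfrac\e2W_{k,i}^2\big).
\end{gather*}
We drop the indices $k,i$ for a moment. The function $W$ is Lipschitz, takes its values in $[-1,0]$,
and is supported in $A_k\times\mathrm{supp}\,\p$. On $(|z|<1/2)$ we have $dd^cW\ge-\g'$, where
$\g'=dd^cq(N_ks)+|dd^cB|$ is extended by zero at the origin. Indeed this inequality holds for each
of the four functions in the maximum. Now
\begin{align*}
dd^cw={}&h(1+\e W)\,dd^cW+\e h\,dW\wedge d^cW\\
&+(1+\e W)(dh\wedge d^cW+dW\wedge d^ch)+\big(W+\tfrac\e2W^2\big)dd^ch.
\end{align*}
Let $0\le\chi_k\le1$ be continuous, supported in $A_k'$ and equal to $1$ near $A_k$, and set
$\g_{k,i}=h\g'+C_k\chi_k\,dd^c|\z|^2$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{low}
dd^cw_{k,i}+\g_{k,i}\ge(1-\e)\,h\,(dd^cW+\g')\ge0\quad\text{on }(|z|<1/2).
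\end{equation}

Fix $\tau>0$. On $(|z|>\tau)$, a function which realizes the maximum defining $W$ is $O(1/S)$ at
that point. The functions $q(N_ks)$ and $B$ vanish to infinite order on their zero sets. So $W$ is
locally a maximum of smooth functions whose $C^2$ norms are $o(1)$, uniformly, and
$dd^cw\ge-o(1)F^*\a_i$ on $(|z|>\tau)$.

The annuli in \eqref{c1} are disjoint, so \eqref{c1}--\eqref{c3} give
$\sum_k\g_{k,i}<(1+6\e)f^*\a_i$. We can therefore apply Lemma \ref{ext} to
$(1+6\e)^{-1}\sum_kw_{k,i}$ and $(1+6\e)^{-1}\sum_k\g_{k,i}$. Let $v_i$ be the resulting function.
A point lies in at most two of the $A_k$, and $h_{k,i}\le Cr^2$, so we can achieve $|v_i|\le\e$.

Near $\Sigma_{k,i}=\{s=-a_{k,i},\ \log|z|=-S_{k,i}\}$ we have $q(N_ks)>1$ and
$\vartheta(N_{k+1}s)=1$. Thus $W_{k,i}$ coincides there with
$$P_{k,i}=\max(-1,\ s/a_{k,i},\ \log|z|/S_{k,i}).$$
By \eqref{low} and Lemma \ref{ext}, $F^*(\a_i+dd^cv_i)\ge(1-7\e)h_{k,i}\,dd^cP_{k,i}$ near
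$\Sigma_{k,i}$. As $h_{k,i}$ is continuous and $(dd^cP_{k,i})^n$ is carried by $\Sigma_{k,i}$, we infer
\begin{equation}\label{mass}
F^*(\a_i+dd^cv_i)^n\ge(1-7\e)^n\,h_{k,i}^n\,(dd^cP_{k,i})^n\quad\text{on }U.
\end{equation}

\vskip.1cm
{\it Step 3: the drops add up.} Let $\f$ be as in 2). Write $F^*\theta=dd^c\rho$ near
$\overline U$ with $\rho$ smooth, and set $\Psi=\f\circ F+\rho$. This function is psh. Its mean value
$\mathcal M(a,b)$ on $\{s=-a,\ \log|z|=-b\}$ is nonincreasing in $a$ and in $b$, and is at least
$\Psi(0,0)$. By \eqref{mass} and Lemma \ref{mean},
$$\mathcal M(\e a_{k,i},\e S_{k,i})-\mathcal M(a_{k,i},S_{k,i})\ge(1-8\e)\,c_i\langle h_{k,i}\rangle.$$
Order the pairs $(k,i)$ lexicographically. From one pair to the next, both $a_{k,i}$ and $S_{k,i}$
are multiplied by a factor at most $\e$. These inequalities can therefore be chained, which gives
$$\Psi(0,0)+(1-8\e)\sum_{k<K}\sum_{i=0,1}c_i\langle h_{k,i}\rangle
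\le\lim_{a\to0}\mathcal M(a,\e^{2K}S).$$
Since $\f\le0$, the right side is at most $\rho(0,0)+T_\theta(f)+\e$ when $S$ is large,
independently of $\f$. Together with \eqref{T}, this proves 2).
\end{proof}

\section{The subsolution problems}

To apply Baire's theorem we need a closedness property. The end of its proof follows
\cite[Theorem 4.8]{GZ05}.

\begin{lem}\label{closed}
On an open set of $\C^n$, let $u_j$ be continuous psh functions converging locally uniformly to $u$, and let
$\f_j$ be uniformly bounded psh functions converging in $L^1_{loc}$ to a psh function $\f$.
Let $\nu_j\to\nu$ be positive measures with $\nu_j\le(dd^cu_j)^n$ and $\nu_j\le(dd^c\f_j)^n$.
Then $\nu\le(dd^c\f)^n$.
\end{lem}

\begin{proof}
Let $\chi\ge0$ be a test function, and let $u'$ be a smooth psh function uniformly close to $u$ near
its support. If $\p$ is psh and $|\p|\le A$, then $\pm dd^c(\chi\p)\le C\,dd^c(\p+(\p+A)^2+|z|^2)$.
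Integration by parts and the Chern-Levine-Nirenberg inequalities thus give
$$\Big|\int\chi\p\,\big((dd^cu_j)^n-(dd^cu')^n\big)\Big|\le C'\sup|u_j-u'|.$$
Apply this to $\f_j$ and to $\max(\f_j,\f)$, which both converge to $\f$ in $L^1_{loc}$. As $u'$
is arbitrarily close to $u$, we get $\int\chi(\f-\f_j)^+d\nu_j\to0$.

Choose $\eta_j\to0$ so slowly that $\int_{(\f_j\le\f-\eta_j)}\chi\,d\nu_j\to0$. By Hartogs' lemma,
$\Phi_j=\max(\f_j,\f-\eta_j)$ converges to $\f$ in capacity, so
$(dd^c\Phi_j)^n\to(dd^c\f)^n$. Finally $(dd^c\Phi_j)^n\ge\mathbf 1_{(\f_j>\f-\eta_j)}\nu_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For $m\ge2$, let $\mathcal Z_m$ be the set of pairs $(u_0,u_1)\in\mathcal C^2$ for which there are
$t\in[1/m,1-1/m]$ and an $\o$-psh function $\f$ such that
$$-m\le\f\le0,\qquad\MA(\f)\ge(1-t)\MA(u_0)+t\,\MA(u_1).$$
The last measure is at most $(\o_{u_0}+\o_{u_1})^n$, so $\mathcal Z_m$ is closed by Lemma \ref{closed}.
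We show that it has empty interior.

By Richberg's theorem, the pairs such that $\a_i=\o_{u_i}$ are K\"ahler forms are dense. Fix one, and
apply Proposition \ref{key} with $\Omega=Z=X$ and $\theta=\o$. Here $d\equiv1$, so $T_{\a_0}(f)>1/\e$.
By Jensen's formula, $|T_{\a_i}(f)-T_\o(f)|\le\mathrm{osc}\,u_i$. Since $n\ge2$, there is $c>0$ such that
$(1-t)^{1/n}+t^{1/n}\ge1+c$ on $[1/m,1-1/m]$. If $(u_0+v_0,u_1+v_1)$ belonged to $\mathcal Z_m$, we would get
$$-m\le\f(f(0))\le\big(1-(1-\e)(1+c)\big)T_\o(f)+O(1).$$
The right side tends to $-\infty$ as $\e\to0$. So $(u_0,u_1)$ is a limit of pairs outside $\mathcal Z_m$.
The space $\mathcal C^2$ is complete, and the first statement follows from Baire's theorem.

Take a generic pair and set $u=(1-y)u_0+yu_1$, $0<y<1$. Then
$$\MA(u)\ge(1-y)^n\MA(u_0)+y^n\MA(u_1).$$
Multiplied by $A_y=((1-y)^n+y^n)^{-1}$, the right side is a probability measure with unbounded
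potential. Since $A_y\to1$ as $y\to0$, this proves the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $B$ run over a countable basis of balls of $\Omega$. Let $\mathcal Z_{B,m}$ be the set of pairs
$(u_0,u_1)\in\mathcal C_0^2$ for which some psh function $\f$ satisfies
\begin{gather*}
u_0+u_1\le\f\le0,\qquad(dd^c\f)^n\ge(dd^cu_0)^n+(dd^cu_1)^n,\\
\f\ge u_0+u_1+1/m\ \text{ on }B.
\end{gather*}
It is closed by Lemma \ref{closed}. The functions of $\mathcal C_0$ which are smooth and strictly psh
in $\Omega$ are dense: add a small multiple of a strictly psh element of $\mathcal C_0$ (see \cite{KR})
and use Richberg's theorem. Fix two of them, $u_0$ and $u_1$, and set $u=u_0+u_1$.
Choose an open set $\Omega'\Subset\Omega$ containing the center $x$ of $B$, such that $u>-1/(2m)$ on
$\Omega\setminus\Omega'$.

Apply Proposition \ref{key} to $\Omega'\subset Z=\Omega$, with $\theta=0$ and $\a_i=dd^cu_i$.
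Since $T_{\a_0}(f)\le\sup|u_0|$, the second alternative holds in 1) for small $\e$. Hence
$\langle u\circ f\rangle\ge-1/(2m)-o(1)$ as $\e\to0$. If $(u_0+v_0,u_1+v_1)$ belonged to
$\mathcal Z_{B,m}$, then 2) with $c_0=c_1=1$ and Jensen's formula would give
$$u(f(0))+\frac1m-2\e\le\f(f(0))\le u(f(0))+\frac1{2m}+o(1),$$
which is absurd. Thus $\mathcal Z_{B,m}$ has empty interior.

By Baire's theorem there is a pair $(u_0,u_1)$ of nonzero functions outside all the $\mathcal Z_{B,m}$.
Set $u=u_0+u_1$ and $\nu=(dd^cu_0)^n+(dd^cu_1)^n\le(dd^cu)^n$. Suppose that $\nu=(dd^c\f)^n$ with
$\f\in\mathcal C_0$. The comparison principle gives $\f\ge u$. By continuity and the choice of the pair,
$\f=u$. Hence $dd^cu_0\wedge(dd^cu_1)^{n-1}=0$. The sets $O_\eta=(u_0<\eta u_1-\eta)$ are relatively
compact and exhaust $\Omega$ as $\eta\to0$, and
$$\eta\int_{O_\eta}(dd^cu_1)^n\le\int_{O_\eta}dd^cu_0\wedge(dd^cu_1)^{n-1}=0.$$
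So $u_1=0$, a contradiction.

To get compact support we argue as in \cite{KN}. If all the measures $\mathbf 1_{(u\le-1/j)}\nu$ had
solutions $\f_j\in\mathcal C_0$, the comparison principle would give
$\f_j+\max(u,-1/j)\le\f_l\le\f_j$ for $l\ge j$. The $\f_j$ would converge uniformly to a solution for
$\nu$. So one of these measures is the required $\mu$.
\end{proof}

\section{Measures with bounded potential}

We finally replace Theorem \ref{GZ}, for $p=\infty$, by a criterion which is homogeneous of degree
$1/n$ in $\mu$. It is a global form of the duality used by B.Gaveau \cite{Ga}.

For positive measures $\mu=F\l$ and $\nu=G\l$, the measure
$\mu^{1/n}\nu^{1-1/n}:=F^{1/n}G^{1-1/n}\l$ does not depend on $\l$. A {\it test form} is a finite
family $\mathbf t=(g_j,v_j)$, where the $g_j\ge0$ are smooth and the $v_j$ are bounded and $\o$-psh. We set
$$T_{\mathbf t}=\sum_jg_j\,\o_{v_j}^{n-1},\qquad
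\mu(\mathbf t)=\sum_j\int_Xg_j\,\mu^{1/n}\MA(v_j)^{1-1/n}.$$
For a positive current $T$ of bidimension $(1,1)$, let
$\mu(T)=\sup\{\mu(\mathbf t)\,/\,T_{\mathbf t}\le T\}$.

\begin{thm}\label{D}
Let $\mu$ be a non-pluripolar probability measure and $M>0$. The potential of $\mu$ has oscillation
at most $2M$ if and only if
$$\mu(T)\le\int_XT\wedge\o+M\,\|dd^cT\|$$
for every positive current $T$ of bidimension $(1,1)$ such that $dd^cT$ is a signed measure.
Here $\|\cdot\|$ denotes the total variation.
\end{thm}

\begin{proof}
Assume that $\mu=\MA(\f)$ with $|\f|\le M$, and that $T=T_{\mathbf t}+T'$ with $T'\ge0$. By \eqref{mixed},
$\mu(\mathbf t)\le\int T_{\mathbf t}\wedge\o+\int\f\,dd^cT_{\mathbf t}$. Approximating $\f$ from above by
smooth $\o$-psh functions, we also get $0\le\int T'\wedge\o+\int\f\,dd^cT'$. The inequality follows by
adding these two.

Conversely, let $\mathcal K$ be the set of $\o$-psh functions $\p$ with $|\p|\le M$. It is convex and
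compact in $L^1$. Fix $\mathbf t$, and let $s=\sup_{\mathcal K}\int\p\,dd^cT_{\mathbf t}$.
In the space of pairs $(a,\b)$ made of a continuous function and a continuous real $(1,1)$-form, consider
the open convex neighborhood $O=\{|a|<M,\ \b>-\o\}$ of the origin. The linear form
$(\p,dd^c\p)\mapsto\int\p\,dd^cT_{\mathbf t}$, defined for smooth $\p$, is at most $s$ on $O$.
By the Hahn-Banach theorem it extends to a form $(a,\b)\mapsto\int a\,d\nu-\int\b\wedge T'$ with the same
bound. This means that
$$T'\ge0,\qquad dd^c(T_{\mathbf t}+T')=\nu,\qquad M\|\nu\|+\int T'\wedge\o\le s.$$
The hypothesis, applied to $T_{\mathbf t}+T'$, gives $\mu(\mathbf t)\le\int T_{\mathbf t}\wedge\o+s$.

In other words, each affine function $\p\mapsto\int T_{\mathbf t}\wedge\o_\p-\mu(\mathbf t)$ has a
nonnegative supremum on $\mathcal K$. These functions form a convex cone. They are continuous on
$\mathcal K$, because $dd^cT_{\mathbf t}$ does not charge pluripolar sets \cite[Lemma 5.2]{Ce}.
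By the minimax theorem, they are all nonnegative at some $\p\in\mathcal K$. Thus
$$\o_\p\wedge\o_v^{n-1}\ge\mu^{1/n}\MA(v)^{1-1/n}$$
for all bounded $\o$-psh functions $v$.

Let $\f\le0$ be the potential of $\mu$ and $v_0=\sum_{j\ge1}2^{-j}j^{-1}\max(\f,-j)$. Then $v_0$ is
bounded and $\mu\ll\MA(v_0)$. For $v=(1-\e)\p+\e v_0$ we have $\mu\ll\MA(v)$ and
$$\MA(v)\ge(1-\e)\,\o_\p\wedge\o_v^{n-1}\ge(1-\e)\,\mu^{1/n}\MA(v)^{1-1/n}.$$
Hence $\MA(v)\ge(1-\e)^n\mu$. Letting $\e\to0$ we get $\MA(\p)\ge\mu$, and equality holds because
both measures have mass $1$.
\end{proof}

\end{document}
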